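\documentclass[a4paper,leqno,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage[textwidth=13cm,textheight=21cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\theoremstyle{definition}
\newtheorem{rmrk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\wt}{\widetilde}
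\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pic}{Pic}

\title{Twisted Maass cusp forms on hyperbolic orbisurfaces and the Phillips--Sarnak conjecture for characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a cofinite Fuchsian group with cusps, of genus $g\geq1$. Its unitary characters which are trivial on parabolic and elliptic elements form a torus of dimension $2g$. We show that almost every character in this torus carries no Maass cusp form at all. This proves the Phillips--Sarnak conjecture for these character varieties, with no hypothesis on multiplicities. The proof goes through non-unitary twists: we show that the complex characters which carry a cusp form of a given eigenvalue have codimension at least two. For cocompact groups the same argument shows that the twisted spectrum is generically simple.
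\end{abstract}

\bigskip
{\noindent\small\textbf{Keywords} --- hyperbolic orbisurface, Maass cusp form, non-unitary character, twisted Laplacian, embedded eigenvalue.}
\newline
{\noindent\small\textbf{Mathematics Subject Classification (2020)} --- Primary: 11F72; Secondary: 11M36, 30F30, 58J50.}

\section*{Introduction}

For a cofinite Fuchsian group $\Gamma\subset\PSL(2,\R)$ with cusps and a character $\chi\colon\Gamma\to\C^\times$ which is trivial on parabolic elements, a \emph{Maass cusp form} of eigenvalue $\lambda$ is a non-zero smooth function $u$ on the upper half plane $\H^2$ such that
$$\Delta u=\lambda u,\qquad u(\gamma z)=\chi(\gamma)u(z)\quad(\gamma\in\Gamma),$$
and which, in every cusp, is square integrable and has vanishing constant term. Here $\Delta=-y^2(\partial_x^2+\partial_y^2)$. If $\chi$ is unitary, the continuous spectrum of $\Delta$ is $[\frac14,\infty)$, and every eigenfunction embedded in it is a cusp form.

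We keep the group fixed and let the character move. Let $X$ be the compact Riemann surface obtained by adding the cusps to $\Gamma\backslash\H^2$, and let $g$ be its genus. The characters of $\Gamma$ which are trivial on all parabolic and elliptic elements are the characters of $\pi_1(X)$. They form a complex torus $\T_\C\simeq(\C^\times)^{2g}$, and the unitary ones form a compact torus $\T\simeq(S^1)^{2g}$.

Our main theorem says that cusp forms occur only for exceptional characters.

\begin{thmalph}[Theorems \ref{thm:codim} and \ref{thm:real}]\label{thm:main}
Let $\Gamma$ be a cofinite Fuchsian group with cusps, of genus $g\geq1$.
\begin{enumerate}
\item For every $\lambda\in\C$, the characters in $\T_\C$ which carry a cusp form of eigenvalue $\lambda$ form a closed analytic subset of complex codimension at least two.
\item For every $T>0$, the characters in $\T$ which carry a cusp form of eigenvalue at most $T$ form a compact subanalytic set $\T(T)$ of real dimension at most $2g-1$.
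\end{enumerate}
In particular, for every $\chi\in\T$ outside a meagre set of Haar measure zero, the pair $(\Gamma,\chi)$ has no Maass cusp form.
\end{thmalph}

For such a character the twisted Laplacian has only finitely many eigenvalues, all smaller than $\frac14$. By the description of the divisor of the twisted Selberg zeta function $Z(s;\chi)$ in \cite[Chapter 10]{He}, this function then has no non-real zero with $\RE s\geq\frac12$. The theorem applies to congruence groups such as $\Gamma_0(11)$, for which the trivial character carries a full Weyl law of cusp forms. The bound $2g-1$ is attained for the commutator subgroup of the modular group (Remark~\ref{rmk:sharp}).

There is also a consequence for untwisted cusp forms. Let $M(\Gamma,T)$ be the number of linearly independent cusp forms for $\Gamma$ with trivial character and eigenvalue at most $T$. Let $\Gamma_N$ be the kernel of $\Gamma\to H_1(X,\Z/N\Z)$, which has index $N^{2g}$.

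\begin{coralph}\label{cor:covers}
For $\Gamma$ as in Theorem~\ref{thm:main} one has $M(\Gamma_N,T)=O_{\Gamma,T}(N^{2g-1})$. Moreover, $\PSL(2,\Z)$ has a decreasing sequence of normal subgroups $\Gamma^{(k)}$ of finite index, with trivial intersection, such that
$$\lim_{k\to\infty}\frac{M(\Gamma^{(k)},T)}{[\PSL(2,\Z):\Gamma^{(k)}]}=0\qquad\text{for every }T>0.$$
\end{coralph}

The proof of Theorem~\ref{thm:main} rests on the fact that a cusp form vanishes at a prescribed point of $X$. It therefore has a counterpart for compact orbisurfaces.

\begin{thmalph}\label{thm:simple}
Let $\Gamma$ be a cocompact Fuchsian group of genus $g\geq1$. For every $\chi\in\T$ outside a meagre set of Haar measure zero, all eigenvalues of the $\chi$-twisted Laplacian are simple.
\end{thmalph}

\paragraph{Relation to previous results.}
Selberg proved that the cusp forms of a congruence subgroup satisfy Weyl's law. Phillips and Sarnak \cite{PS85} found a criterion for a cusp form to be destroyed by a deformation. This led them to conjecture that a generic member of a deformation space has at most finitely many cusp forms, unless a symmetry forces more; see the survey \cite{Sa}. One can deform either the group, in its Teichm\"uller space, or the character. The second version is studied in \cite{PS92,PS94}, and it is the one we settle for the tori $\T$. We prove nothing about the Teichm\"uller version, and we do not exhibit an explicit character without cusp forms.

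Previous work on both versions is mostly conditional. For congruence groups the criterion of \cite{PS85} is the non-vanishing of a Rankin--Selberg $L$-value. Along these lines, Phillips--Sarnak \cite{PS94} for characters and Luo \cite{Luo} for Teichm\"uller deformations obtained the generic failure of Weyl's law, assuming bounds on the multiplicities of cuspidal eigenvalues. Wolpert's theorem on degenerating families \cite{Wo} also needs a multiplicity hypothesis. Petridis and Risager \cite{PR} gave criteria of higher order.

Unconditional results are available in other settings. Colin de Verdi\`ere \cite{CdV} removed the embedded eigenvalues by generic compactly supported perturbations of the metric, which do not preserve constant curvature. Hillairet and Judge \cite{HJ} showed that the generic hyperbolic triangle with one cusp has no positive Neumann eigenvalue; such a triangle does not generate a discrete reflection group. To our knowledge, no cofinite group with cusps was known to have a unitary character, trivial on parabolic elements, with only finitely many cusp forms. Theorem~\ref{thm:simple} is analogous to Uhlenbeck's theorem for generic metrics \cite{Uh}, but it uses only $2g$ parameters.

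The deformations of \cite{PS94} are the one-parameter families
$$\chi_{f,s}(\gamma)=\exp\Big(is\RE\int_{z_0}^{\gamma z_0}f(z)\,dz\Big)\qquad(s\in\R),$$
where $f$ is a holomorphic cusp form of weight two. Almost all of them destroy every cusp form.

\begin{coralph}
Let $\Gamma$ be as in Theorem~\ref{thm:main}. For almost every holomorphic cusp form $f$ of weight two and every $T>0$, the set of $s\in\R$ with $\chi_{f,s}\in\T(T)$ is closed and discrete.
\end{coralph}

\begin{proof}
The map $f\mapsto\chi_{f,1}$ is the universal covering of $\T$. The preimage of $\bigcup_T\T(T)$ is a null set, so almost every real line through the origin meets it in a null set. On a compact segment of such a line the preimage of $\T(T)$ is subanalytic and null, hence finite.
\end{proof}

\paragraph{Outline of the proof.}
We use non-unitary twists, as do B\'enard, Frahm and Spilioti \cite{BFS}. Following M\"uller \cite{Mu}, they work with the non-self-adjoint Laplacians attached to non-unitary twists, and they obtain topological information by factoring these into two first order operators. They also remark that some identities for non-unitary twists might be obtained by continuation from the unitary ones. We use the continuation in the opposite direction. The pairs $(\chi,\lambda)$ which carry a cusp form make up a complex analytic set. If cusp forms existed for a set of unitary characters of positive measure, one of its slices $\lambda=\mathrm{const}$ would contain a hypersurface of $\T_\C$, and a hypersurface contains characters arbitrarily far from $\T$.

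Far from $\T$ the eigenvalue equation splits into its two first order factors. After normalization, the derivatives $\partial u$ and $\bar\partial u$ of a cusp form converge to a holomorphic and an antiholomorphic form, each twisted by a line bundle of degree zero. The two limits agree, up to phases, at $2g-1$ points: the $2g-2$ critical points of the exponential weight, and one cusp. A non-zero form of either kind has only $2g-2$ zeros. From this and the maximum principle we deduce that the limiting problem is solvable only in codimension two, which excludes the hypersurface.

Several ideas come from elsewhere. The use of large complex quasi-momenta goes back to Thomas \cite{Th}. Kn\"orrer and Trubowitz \cite{KT} studied Bloch varieties of flat tori through their behavior at infinity, and Kuchment and Vainberg \cite{KV} related the components of Fermi varieties to embedded eigenvalues. Holomorphic Morse functions serve as exponential weights on Riemann surfaces in the work of Guillarmou and Tzou \cite{GT}. The truncation of constant terms in Section~\ref{subsec:Lap} is that of Lax--Phillips \cite{LP} and Colin de Verdi\`ere \cite{CdV}.

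\paragraph{Organization of the paper.}
Section~\ref{sec:prel} fixes notation and describes cusp forms as functions on the universal cover of $X$. Section~\ref{sec:glue} treats the limiting problem, which involves only the Riemann surface $X$. In Section~\ref{sec:twist} we study cusp forms for non-unitary characters and pass to the limit. The two parts are combined in Section~\ref{sec:variety}, where Theorem~\ref{thm:main}, Corollary~\ref{cor:covers} and Theorem~\ref{thm:simple} are proved.

\section{Preliminaries}\label{sec:prel}

We introduce the surfaces (Section~\ref{subsec:orbi}) and the twisted eigenfunctions (Section~\ref{subsec:char}), and we list the facts on analytic sets that will be needed (Section~\ref{subsec:facts}).

\subsection{Hyperbolic orbisurfaces of finite area}\label{subsec:orbi}

From now on $\Gamma$ is a cofinite Fuchsian group of genus $g\geq1$, with or without cusps. Let $Y=\Gamma\backslash\H^2$, let $X$ be its compactification, and let $E\subset X$ be the set of elliptic points. If $\Gamma$ has cusps, we denote their set by $P\subset X$ and fix $p\in P$. If $\Gamma$ is cocompact, we fix any $p\in X\setminus E$ and put $P=\{p\}$.

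The kernel of the surjection $\Gamma\to\pi_1(X)$ is generated by the parabolic and elliptic elements. The quotient of $\H^2$ by this kernel is the universal cover $\wt X$ of $X$, with the points above the cusps removed.

In a holomorphic coordinate $\zeta$ on $X$ we write the hyperbolic metric as $\mu|d\zeta|^2$, so that $\Delta=-4\mu^{-1}\partial_\zeta\partial_{\bar\zeta}$. The density $\mu$ is smooth away from the cusps and $E$. Near the center of a coordinate centered at a cusp, respectively at an elliptic point of order $m$, one has
\begin{equation}\label{eq:mu}
\mu\leq C|\zeta|^{-2}(\log|\zeta|)^{-2},\qquad\text{respectively}\qquad\mu\leq C|\zeta|^{2/m-2}.
\end{equation}
Distances and pointwise norms of forms on $X$ and $\wt X$ refer to a fixed smooth conformal metric on $X$. Choose $\kappa\in[\frac12,1)$ with $\kappa\geq1-\frac2m$ for all orders $m$ of elliptic points, and define the weight
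$$\varpi=\dist(\cdot,E)^{-\kappa},$$
with $\varpi=1$ if $E$ is empty. It is integrable and bounded below by a positive constant. We also write $\varpi$ for its lift to $\wt X$.

\subsection{Characters and twisted cusp forms}\label{subsec:char}

Let $\cH=H^{1,0}\oplus H^{0,1}\simeq H^1(X,\C)$ be the space of complex harmonic $1$-forms on $X$. Let $\Lambda\subset\cH$ be the lattice of forms with periods in $2\pi i\Z$. For $w\in\cH$ we put $\chi_w(\gamma)=\exp\int_\gamma w$. This identifies $\T_\C$ with $\cH/\Lambda$, and $\chi_w$ is unitary exactly when $\RE w=0$.

For a closed form $w$ on $X$, let $I(w)$ be its primitive on $\wt X$ which vanishes at a fixed base point. A function or form $F$ on $\wt X$ has \emph{multiplier} $\chi$ if $\gamma^*F=\chi(\gamma)F$ for all $\gamma\in\pi_1(X)$. Thus $e^{I(w)}$ has multiplier $\chi_w$.

For $(w,\lambda)\in\cH\times\C$, let $\cS(w,\lambda)$ be the space of smooth functions $u$ on $\H^2$ such that $\Delta u=\lambda u$, $u\circ\gamma=\chi_w(\gamma)u$, and
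\begin{itemize}
\item if $\Gamma$ has cusps, $u$ is square integrable with zero constant term in each cusp;
\item if $\Gamma$ is cocompact, $u$ vanishes at the points above $p$.
\end{itemize}
The \emph{cuspidal variety} and its slices are
$$\cV=\{(w,\lambda):\cS(w,\lambda)\neq0\},\qquad\cV_\lambda=\{w:(w,\lambda)\in\cV\}.$$
They are invariant under translation by $\Lambda$.

\begin{lem}\label{lem:local}
Every $u\in\cS(w,\lambda)$ defines a continuous function on $\wt X$ with multiplier $\chi_w$. It vanishes at the points above $P$, it is smooth away from the points above $P\cup E$, and $\varpi^{-1}|du|$ is locally bounded. In every coordinate disc $\mu u$ is locally integrable, and
\begin{equation}\label{eq:pde}
-4\,\partial_\zeta\partial_{\bar\zeta}u=\lambda\mu u
\end{equation}
holds in the sense of distributions.
\end{lem}

\begin{proof}
In a cusp normalized to have width one, $u$ has an expansion
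$$u=\sum_{k\neq0}c_k\sqrt y\,K_\nu(2\pi|k|y)\,e^{2\pi ikx},\qquad\nu^2=\tfrac14-\lambda.$$
Hence $u$, $\partial_xu$ and $\partial_yu$ are $O(e^{-2\pi y})$. In the coordinate $\zeta=e^{2\pi iz}$ this reads $u=O(|\zeta|)$ and $|du|=O(1)$.

At an elliptic point of order $m$, the function $u$ is smooth in a coordinate $\xi$ on $\H^2$ with $\zeta=\xi^m$, and it is invariant under a non-trivial rotation. Its gradient in $\xi$ is therefore $O(|\xi|)$, and $|du|=O(|\zeta|^{2/m-1})$.

In both cases $\mu u$ is integrable by \eqref{eq:mu}, $u$ is bounded, and $|du|=o(|\zeta|^{-1})$. The boundary terms in Green's formula on the complement of a small disc tend to zero, which gives \eqref{eq:pde}.
\end{proof}

\subsection{Analytic sets}\label{subsec:facts}

We use the following standard facts; see \cite{Ch,GR} for (A1)--(A4) and \cite[Theorem 0.1]{BM} for (A5).
\begin{enumerate}
\item[(A1)] The common zero set of any family of holomorphic functions is analytic.
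\item[(A2)] Let $W\subset\C^d$ be analytic of dimension $k$ at $x$. For every affine subspace $L$ through $x$ one has $\dim_x(W\cap L)\geq k+\dim L-d$. For some $L$ of dimension $d-k$, the point $x$ is isolated in $W\cap L$.
\item[(A3)] Every non-isolated point of an analytic set is the center of a non-constant holomorphic disc in that set. A compact analytic subset of an open set of $\C^d$ is finite.
\item[(A4)] For a holomorphic map $f$ defined on an analytic set, $x\mapsto\dim_xf^{-1}(f(x))$ is upper semicontinuous. The dimension of the source is at most the dimension of the target plus the largest fiber dimension. If $f$ is proper, its image is analytic, of dimension at most that of the source.
\item[(A5)] A compact subanalytic set is the image, under a real analytic map, of a compact real analytic manifold of the same dimension.
\end{enumerate}

\section{A gluing problem for holomorphic forms}\label{sec:glue}

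This section concerns only the Riemann surface $X$. We state the problem in Section~\ref{subsec:statement}, study an evaluation map in Section~\ref{subsec:ev}, and bound the dimension of the set where the problem has a solution in Section~\ref{subsec:dimZ}.

\subsection{Forms twisted by line bundles of degree zero}\label{subsec:statement}

For $b\in H^{0,1}$ and $a\in H^{1,0}$ define the spaces of smooth forms
\begin{align*}
V(b)&=\{A\in\Omega^{1,0}(X):\bar\partial A+b\wedge A=0\},\\
V'(a)&=\{B\in\Omega^{0,1}(X):\partial B+a\wedge B=0\}.
\end{align*}
Let $L_b$ be the trivial smooth line bundle with the holomorphic structure $\bar\partial+b$. Then $V(b)=H^0(X,K_X\otimes L_b)$, so a non-zero element of $V(b)$ has exactly $2g-2$ zeros, counted with multiplicity. The space $V'(a)$ is the same object for the conjugate Riemann surface.

Fix a set $D\subset X$ of $2g-1$ distinct points, and a coordinate $\zeta$ at each of them. For $x\in D$ let $A(x)$ and $B(x)$ be the coefficients of $d\zeta$ and $d\bar\zeta$ at $x$. Given $\varepsilon\in(\C^\times)^D$, let $Z_\varepsilon\subset H^{1,0}\times H^{0,1}$ be the set of $(a,b)$ for which there is a non-zero pair $(A,B)\in V(b)\times V'(a)$ with
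\begin{equation}\label{eq:glue}
B(x)=\varepsilon_xA(x)\qquad\text{for all }x\in D.
\end{equation}

\begin{thm}\label{thm:glue}
For every $\varepsilon\in(\C^\times)^D$, the set $Z_\varepsilon$ is closed analytic of dimension at most $2g-2$.
\end{thm}

The proof is given in the next two subsections.

\subsection{The evaluation map}\label{subsec:ev}

The map $b\mapsto L_b$ is the universal covering of $\Pic^0(X)$, and its kernel is $\{\ell^{0,1}:\ell\in\Lambda\}$. Let $X^{(2g-2)}$ be the compact complex manifold of effective divisors of degree $2g-2$, and put
$$\cQ=\{(b,\mathfrak d)\in H^{0,1}\times X^{(2g-2)}:\mathcal O(\mathfrak d)\simeq K_X\otimes L_b\}.$$
This is a possibly disconnected covering of $X^{(2g-2)}$ with group $\Lambda$. It is thus a complex manifold of dimension $2g-2$, and the projection $\cQ\to H^{0,1}$ is holomorphic and proper.

For $y=(b,\mathfrak d)\in\cQ$ there is a form $A_y\in V(b)$ with divisor $\mathfrak d$, unique up to a scalar. Since $D$ has $2g-1$ points, $A_y$ does not vanish at all of them. We can therefore define
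$$\ev\colon\cQ\to\mathbb P(\C^D),\qquad\ev(y)=[A_y(x)]_{x\in D}.$$

\begin{lem}\label{lem:ev}
The map $\ev$ is holomorphic. The action of an element of $\Lambda$ on $\cQ$ changes $\ev$ by a constant diagonal unitary matrix.
\end{lem}

\begin{proof}
View $b$ as a $(0,1)$-form on $\cQ\times X$. It is $\bar\partial$-closed, so $\bar\partial+b$ is a holomorphic structure on the pullback of $K_X$. The resulting line bundle is isomorphic, on each $\{y\}\times X$, to the bundle of the universal divisor. By Grauert's theorem on direct images \cite{GR}, the two bundles are isomorphic locally over $\cQ$. So, locally in $y$, the forms $A_y$ can be chosen as the restrictions of one holomorphic section. The form $b$ restricts to zero on $\cQ\times\{x\}$, hence $y\mapsto A_y(x)$ is holomorphic.

For $\ell\in\Lambda$, the function $e^{-I(\ell)}$ is defined on $X$ and has modulus one. Multiplication by it maps $V(b)$ onto $V(b+\ell^{0,1})$ and preserves divisors. This gives the second assertion.
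\end{proof}

\begin{prop}\label{prop:discrete}
The fibers of $\ev$ are discrete.
\end{prop}

\begin{proof}
For $g=1$ the set $\cQ$ is discrete, so let $g\geq2$. Let $\cN\subset\cQ$ be the set of points which are not isolated in their fiber. It is closed by (A4) and $\Lambda$-invariant by Lemma~\ref{lem:ev}. Suppose that it contains a point $y_0$, and put
$$\cN_0=\{y\in\cN:\ev(y)\in(S^1)^D\cdot\ev(y_0)\}.$$
This set is again closed and $\Lambda$-invariant, so $\cN_0/\Lambda$ is compact.

Choose $x_0\in D$ with $A_{y_0}(x_0)\neq0$. Then $\cN_0$ lies in the open set $\cQ_0$ of pairs $(b,\mathfrak d)$ with $x_0\notin\mathfrak d$. Let $f$ be a non-constant meromorphic function on $X$ whose only pole is $x_0$. The elementary symmetric functions of the values of $f$ on $\mathfrak d$ define a $\Lambda$-invariant holomorphic map $F\colon\cQ_0\to\C^{2g-2}$. Its fibers are discrete, because the fibers of $f$ are finite.

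The function $\|F\|^2$ attains its maximum on $\cN_0$ at some point $y_1$. By (A3) the fiber of $\ev$ through $y_1$ contains a non-constant holomorphic disc centered at $y_1$, and this disc lies in $\cN_0$. By the maximum principle $F$ is constant on the disc, which is a contradiction.
\end{proof}

\subsection{The dimension of the gluing locus}\label{subsec:dimZ}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Apply Section~\ref{subsec:ev} to the conjugate Riemann surface. This gives a complex manifold $\cQ'$, a proper holomorphic map $\cQ'\to H^{1,0}$, and a holomorphic map $\ev'\colon\cQ'\to\mathbb P(\C^D)$ with discrete fibers.

Let $(A,B)$ be a non-zero solution of \eqref{eq:glue}. If one of the two forms were zero, the other would have $2g-1$ zeros and would be zero too. So both are non-zero, and $Z_\varepsilon$ is the image of
$$\mathcal Z=\{(y',y)\in\cQ'\times\cQ:\ev'(y')=\varepsilon\cdot\ev(y)\}$$
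under the proper map $\cQ'\times\cQ\to H^{1,0}\times H^{0,1}$. The projection $\mathcal Z\to\cQ$ has discrete fibers, so $\dim\mathcal Z\leq2g-2$. We conclude by (A4).
\end{proof}

\section{Cusp forms for non-unitary twists}\label{sec:twist}

We show in Section~\ref{subsec:Lap} that the cuspidal variety is analytic. In Section~\ref{subsec:limit} we state how it is related at infinity to the gluing problem. The proof consists of an a priori bound (Section~\ref{subsec:apriori}), an estimate of the contribution of the eigenvalue (Section~\ref{subsec:eigen}), and a computation at the points of $D$ (Section~\ref{subsec:match}).

\subsection{The twisted Laplacian}\label{subsec:Lap}

If $\Gamma$ has cusps, fix $y_0$ so large that the regions $\{y\geq y_0\}$ in the various cusps, with the cusps added, are disjoint embedded discs in $X\setminus E$. In all cases, choose for $w\in\cH$ a smooth closed form $w_c$ on $X$ which is cohomologous to $w$ and vanishes on these discs and near $P\cup E$. We can do this so that $w\mapsto w_c$ is complex linear and maps real forms to real forms.

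The substitution $u=e^{I(w_c)}\varphi$ turns functions with multiplier $\chi_w$ into functions $\varphi$ on $Y$. It turns $\Delta$ into the twisted Laplacian
$$\Delta_w\varphi=\Delta\varphi-2\langle w_c,d\varphi\rangle+\big(d^*w_c-\langle w_c,w_c\rangle\big)\varphi,$$
where the hyperbolic inner product is extended bilinearly. This operator is polynomial in $w$, and it is not self-adjoint in general.

Let $\cD$ be the following closed subspace of the domain of the self-adjoint operator $\Delta$ on $L^2(Y)$, with the graph norm. If $\Gamma$ has cusps, $\cD$ consists of the functions whose constant terms vanish for $y>y_0$. If $\Gamma$ is cocompact, it consists of the functions which vanish at $p$. The constant term of an eigenfunction solves an ordinary differential equation in $y$, so in both cases
$$\cS(w,\lambda)\simeq\ker\big(\Delta_w-\lambda\colon\cD\to L^2(Y)\big).$$
For a function whose constant terms vanish for $y>y_0$, Wirtinger's inequality gives, in each cusp,
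\begin{equation}\label{eq:wirt}
\int_{y>R}|\varphi|^2\,\frac{dx\,dy}{y^2}\leq(2\pi R)^{-2}\|d\varphi\|^2_{L^2}\qquad(R\geq y_0).
\end{equation}
Together with Rellich's theorem, this shows that the unit ball of $\cD$ for the norm $\|\varphi\|_{L^2}+\|d\varphi\|_{L^2}$ is relatively compact in $L^2(Y)$.

\begin{prop}\label{prop:analytic}
The set $\cV$ is a closed analytic subset of $\cH\times\C$.
\end{prop}

\begin{proof}
The operator $\Delta+1\colon\cD\to L^2(Y)$ is bounded below. The operator $\Delta_w-\lambda$ differs from it by a constant and a first order operator with compactly supported coefficients, and both are compact on $\cD$. Hence $\Delta_w-\lambda$ has finite-dimensional kernel and closed range.

Let $\mathcal K$ and $\mathcal R$ be the kernel and the range at a given point $(w_0,\lambda_0)$. Near this point, the block $\mathcal K^\perp\to\mathcal R$ of $\Delta_w-\lambda$ is invertible. Its Schur complement $S(w,\lambda)\colon\mathcal K\to\mathcal R^\perp$ is holomorphic in $(w,\lambda)$, and its kernel is isomorphic to $\cS(w,\lambda)$. So $\cV$ is locally the common zero set of the minors of size $\dim\mathcal K$ of $S(w,\lambda)$, taken in orthonormal bases. Now apply (A1).
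\end{proof}

\begin{lem}\label{lem:count}
For every $T>0$, the sum $\sum_{0\leq\lambda\leq T}\dim\cS(w,\lambda)$ is bounded uniformly in $\chi_w\in\T$.
\end{lem}

\begin{proof}
We may take $w$ imaginary and in a fixed compact set. The twisted Laplacian is then self-adjoint, and on the sum of the spaces in question one has $\|d\varphi+\varphi w_c\|_{L^2}\leq\sqrt T\|\varphi\|_{L^2}$. Hence $\|d\varphi\|_{L^2}\leq(\sqrt T+C)\|\varphi\|_{L^2}$ on this sum. The compactness noted after \eqref{eq:wirt} bounds the dimension of any subspace of $\cD$ with this property.
\end{proof}

\subsection{The limit of large twists}\label{subsec:limit}

The canonical linear system of $X$ has no base point. By Bertini's theorem there is a non-zero holomorphic $1$-form $\alpha$ whose zeros $q_1,\ldots,q_{2g-2}$ are simple and lie outside $P\cup E$. We fix it, and put
$$\Phi=I(\alpha),\qquad D=\{p,q_1,\ldots,q_{2g-2}\}.$$
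At each $x\in\wt X$ we fix an \emph{adapted coordinate} $\zeta$, centered at $x$ and defined on a neighborhood of $\{|\zeta|\leq2r\}$, where $0<r=r(x)<e^{-2}$. We require that
$$\Phi=\Phi(x)+\zeta^k,$$
with $k=2$ if $x$ lies above a zero of $\alpha$ and $k=1$ otherwise. We also require that no point of this neighborhood, except possibly $x$, lies above $P\cup E$. Let $U_x=\{|\zeta|<r\}$. For each $x\in D$ we choose a lift $\tilde x$, and we use its adapted coordinate in the definition of $Z_\varepsilon$.

\begin{thm}\label{thm:limit}
Let $\lambda\in\C$, and let
$$w_n=\RE(t_n\alpha)+i\eta_n,$$
where $t_n\in\C$, $|t_n|\to\infty$, and the $\eta_n$ are real harmonic forms. After passing to a subsequence, there are $\xi,\xi'\in\cH$ and $\varepsilon\in(S^1)^D$ with the following property. If $h_n\to h$ in $\cH$ and $w_n+h_n\in\cV_\lambda$ for infinitely many $n$, then
$$\big((\xi'+h)^{1,0},(\xi+h)^{0,1}\big)\in Z_\varepsilon.$$
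\end{thm}

We first define $\xi$, $\xi'$ and $\varepsilon$. The forms $w_n-t_n\alpha$ and $w_n-\overline{t_n\alpha}$ are imaginary. Since $\T$ is compact, we may assume that they converge modulo $\Lambda$ to imaginary forms $\xi$ and $\xi'$, respectively. For $x\in D$ choose $\omega_{n,x}\in S^1$ with $t_n\omega_{n,x}^k=-|t_n|$, where $k$ is the exponent at $\tilde x$. We may assume that
\begin{equation}\label{eq:theta}
\theta_{n,x}=\omega_{n,x}\,e^{i\IM(t_n\Phi(\tilde x))}
\end{equation}
converges to some $\theta_x\in S^1$. We put
\begin{equation}\label{eq:eps}
\varepsilon_x=-\theta_x^2\,e^{I(\xi-\xi')(\tilde x)}.
\end{equation}
None of these choices involves $h$.

Now let $h_n\to h$ and, along a further subsequence, $0\neq u_n\in\cS(w_n+h_n,\lambda)$. On $\wt X$ define
$$v_n=e^{-\RE(t_n\Phi)}u_n,\qquad\wt A_n=e^{-t_n\Phi}\,\partial u_n,\qquad\wt B_n=e^{-\overline{t_n\Phi}}\,\bar\partial u_n,$$
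so that
\begin{equation}\label{eq:du}
du_n=e^{t_n\Phi}\wt A_n+e^{\overline{t_n\Phi}}\wt B_n.
\end{equation}
The multipliers of $\wt A_n$ and $\wt B_n$ converge to $\chi_{\xi+h}$ and $\chi_{\xi'+h}$. The multipliers of $v_n$, $\wt A_n$ and $\wt B_n$ all have modulus $|\chi_{h_n}|$.

Fix a compact set $K\subset\wt X$ whose interior projects onto $X$. Suprema of $\wt A_n$ and $\wt B_n$ are always taken away from the points above $P\cup E$. By Lemma~\ref{lem:local}, the function $u_n$ is not constant, and we can normalize it so that
\begin{equation}\label{eq:norm}
\sup_K\varpi^{-1}\big(|\wt A_n|+|\wt B_n|\big)=1.
\end{equation}
Put $M_n=\sup_K|v_n|$. Any compact subset of $\wt X$ is covered by finitely many translates of $K$, and $h_n$ is bounded. On such a subset we therefore have
\begin{equation}\label{eq:compact}
|v_n|\leq CM_n,\qquad|\wt A_n|+|\wt B_n|\leq C\varpi.
\end{equation}
Here and below, constants are independent of $n$.

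\subsection{An a priori bound}\label{subsec:apriori}

\begin{lem}\label{lem:apriori}
For large $n$ one has $M_n\leq C|t_n|^{\kappa-1}$. If $x$ lies above $P$, then
$$|v_n(\zeta)|\leq C\min\big(|\zeta|,|t_n|^{-1}\big)\qquad\text{on }U_x.$$
\end{lem}

\begin{proof}
Let $\zeta\in U_x$, for any $x\in\wt X$. Choose $\omega\in S^1$ with $t_n\omega^k=-|t_n|$. If $k=2$, choose the sign of $\omega$ so that $\RE(t_n\zeta\omega)\leq0$. In both cases
$$\RE\big(t_n\Phi(\zeta+s\omega)-t_n\Phi(\zeta)\big)\leq-|t_n|s^k\qquad(0\leq s\leq r).$$
Integrating \eqref{eq:du} along this segment and using \eqref{eq:compact}, we get
\begin{equation}\label{eq:segment}
|v_n(\zeta)|\leq Ce^{-|t_n|r^k}M_n+C\int_0^re^{-|t_n|s^k}\varpi(\zeta+s\omega)\,ds.
\end{equation}
If $x$ does not lie above $E$, then $\varpi$ is bounded on $\{|\zeta|\leq2r\}$ and the integral is $O(|t_n|^{-1/k})$. If $x$ lies above $E$, then $k=1$ and $\varpi(\zeta+s\omega)\leq C|s-s_0|^{-\kappa}$ for $s_0=-\RE(\zeta\bar\omega)$. Splitting the integral at $|s-s_0|=|t_n|^{-1}$ shows that it is $O(|t_n|^{\kappa-1})$.

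Cover $K$ by finitely many discs $U_x$. Since $\kappa\geq\frac12$, we obtain
$$M_n\leq Ce^{-c|t_n|}M_n+C|t_n|^{\kappa-1}$$
with $c>0$, and the first assertion follows.

Now let $x$ lie above $P$. Then $k=1$ and $\varpi$ is bounded, so \eqref{eq:segment} gives $|v_n|\leq C|t_n|^{-1}$ on $U_x$. It remains to treat $|\zeta|\leq|t_n|^{-1}$. On this disc $\RE(t_n\Phi)$ varies by at most $2$, and $u_n$ vanishes at its center. Integrating \eqref{eq:du} from $0$ to $\zeta$ gives $|v_n(\zeta)|\leq C|\zeta|$.
\end{proof}

\subsection{The contribution of the eigenvalue}\label{subsec:eigen}

We now show that the right-hand side of \eqref{eq:pde} disappears in the limit, although $\mu$ is singular.

\begin{lem}\label{lem:conv}
There are a holomorphic form $\wt A$ and an antiholomorphic form $\wt B$ on $\wt X$, not both zero, such that along a subsequence
$$\varpi^{-1}\big(|\wt A_n-\wt A|+|\wt B_n-\wt B|\big)\longrightarrow0$$
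uniformly on compact sets. Their multipliers are $\chi_{\xi+h}$ and $\chi_{\xi'+h}$.
\end{lem}

\begin{proof}
On a disc $U_x$ we identify forms with their coefficients. By \eqref{eq:pde}, the distribution $f_n=\partial_{\bar\zeta}\wt A_n$ is an integrable function with $|f_n|=\frac14|\lambda|\mu|v_n|$. Let
$$R_n(\zeta)=\frac1\pi\int_{U_x}\frac{f_n(\zeta')}{\zeta-\zeta'}\,d^2\zeta'$$
be its Cauchy transform. We claim that $\varpi^{-1}R_n\to0$ uniformly on $U_x$. There are three cases.

If $\mu$ is bounded on $U_x$, then $|R_n|\leq CM_n$, and $M_n\to0$ by Lemma~\ref{lem:apriori}.

If $x$ lies above $E$, then $\mu\leq C|\zeta|^{-1-\kappa}$ by \eqref{eq:mu}. Since $0<\kappa<1$, scaling gives
$$|R_n(\zeta)|\leq CM_n\int_\C\frac{d^2\zeta'}{|\zeta'|^{1+\kappa}|\zeta-\zeta'|}=C'M_n|\zeta|^{-\kappa}.$$

If $x$ lies above a cusp, then \eqref{eq:mu} and Lemma~\ref{lem:apriori} give $|f_n(\zeta)|\leq C\rho_n(|\zeta|)$, where
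$$\rho_n(s)=\frac{\min(s,|t_n|^{-1})}{s^2(\log s)^2}.$$
This function is decreasing on $(0,e^{-2})$. By the Hardy--Littlewood rearrangement inequality, the integral of $\rho_n(|\zeta'|)|\zeta-\zeta'|^{-1}$ over $\zeta'\in U_x$ is largest at $\zeta=0$. Hence $|R_n|\leq C\int_0^r\rho_n(s)\,ds$. The functions $\rho_n$ tend to zero pointwise and are dominated by the integrable function $s^{-1}(\log s)^{-2}$. This proves the claim.

By Weyl's lemma, $\wt A_n-R_n$ is holomorphic on the whole of $U_x$. It is bounded by $C\varpi$, hence bounded in $L^1(U_x)$, so a subsequence converges locally uniformly to a holomorphic function. The same argument, with $\partial_\zeta$ in place of $\partial_{\bar\zeta}$, applies to $\wt B_n$. A diagonal extraction over a countable cover of $\wt X$ gives $\wt A$ and $\wt B$. The multipliers and the normalization \eqref{eq:norm} pass to the limit.
\end{proof}

\subsection{The contribution of the critical points and the marked point}\label{subsec:match}

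\begin{lem}\label{lem:match}
For every $x\in D$ one has $\theta_x\wt A(\tilde x)+\bar\theta_x\wt B(\tilde x)=0$.
\end{lem}

\begin{proof}
We use the adapted coordinate at $\tilde x$ and write $\omega=\omega_{n,x}$. Let $J=[-r,r]$ if $x$ is a zero of $\alpha$, and $J=[0,r]$ if $x=p$. For $s\in J$ we have $t_n\Phi(s\omega)=t_n\Phi(\tilde x)-|t_n|s^k$. By \eqref{eq:du} and \eqref{eq:theta},
\begin{multline}\label{eq:laplace}
e^{-\RE(t_n\Phi(\tilde x))}\int_J\frac{d}{ds}u_n(s\omega)\,ds\\
=\int_Je^{-|t_n|s^k}\big(\theta_{n,x}\wt A_n(s\omega)+\bar\theta_{n,x}\wt B_n(s\omega)\big)\,ds.
\end{multline}
The left-hand side is the difference of two boundary terms. A term at $s=\pm r$ is $O(e^{-|t_n|r^k}M_n)$. The term at $s=0$ occurs only for $x=p$, and it vanishes because $u_n(\tilde p)=0$. So the left-hand side is exponentially small in $|t_n|$.

Divide \eqref{eq:laplace} by $\int_Je^{-|t_n|s^k}ds$, which is of size $|t_n|^{-1/k}$. The weight $\varpi$ is bounded on $\{|\zeta|\leq r\}$, so $\wt A_n$ and $\wt B_n$ converge uniformly there to continuous limits. The right-hand side therefore tends to $\theta_x\wt A(\tilde x)+\bar\theta_x\wt B(\tilde x)$, while the left-hand side tends to zero.
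\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By Lemma~\ref{lem:conv}, the forms
$$A=e^{-I(\xi+h)}\wt A,\qquad B=e^{-I(\xi'+h)}\wt B$$
descend to $X$ and are not both zero. Since $\bar\partial\wt A=0$ and $\partial\wt B=0$, we have $A\in V((\xi+h)^{0,1})$ and $B\in V'((\xi'+h)^{1,0})$. Lemma~\ref{lem:match} reads $\wt B(\tilde x)=-\theta_x^2\wt A(\tilde x)$. The common factor $e^{-I(h)(\tilde x)}$ cancels, and \eqref{eq:eps} gives $B(x)=\varepsilon_xA(x)$ for all $x\in D$.
\end{proof}

\section{The cuspidal variety}\label{sec:variety}

We bound the dimension of $\cV_\lambda$ in Section~\ref{subsec:codim}. In Section~\ref{subsec:PS} we return to unitary characters and prove the results of the introduction.

\subsection{The dimension bound}\label{subsec:codim}

\begin{thm}\label{thm:codim}
For every $\lambda\in\C$, the analytic set $\cV_\lambda\subset\cH$ has dimension at most $2g-2$.
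\end{thm}

Suppose that this fails. Let $\cW$ be the union of the irreducible components of $\cV_\lambda$ of dimension at least $2g-1$. It is a non-empty, closed, $\Lambda$-invariant analytic set. By (A2),
\begin{equation}\label{eq:slice}
\dim_w(\cW\cap L)\geq1
\end{equation}
for every $w\in\cW$ and every complex affine plane $L$ through $w$. Fix $w_*\in\cW$. We first show that $\cW$ reaches infinity in the directions covered by Theorem~\ref{thm:limit}.

\begin{lem}\label{lem:infinity}
There are $t_n\in\C$ with $|t_n|\to\infty$ and real harmonic forms $\eta_n$ such that $w_*+\RE(t_n\alpha)+i\eta_n\in\cW$.
\end{lem}

\begin{proof}
Let $\Pi=\{\RE(t\alpha):t\in\C\}$ and $\cW_0=\{w\in\cW:\RE(w-w_*)\in\Pi\}$. The set $\cW_0$ is closed and $\Lambda$-invariant. If the lemma fails, then $\RE w$ is bounded on $\cW_0$, so $\cW_0/\Lambda$ is compact. Hence $\|\RE w\|^2$, for a Euclidean norm on real harmonic forms, attains its maximum on $\cW_0$ at some point $w'$.

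Let $L=w'+\C\alpha+\C\bar\alpha$. Since $\RE(c\alpha+c'\bar\alpha)=\RE((c+\bar c')\alpha)\in\Pi$, we have $\cW\cap L\subset\cW_0$. By \eqref{eq:slice} and (A3), the set $\cW_0$ contains a non-constant holomorphic disc centered at $w'$. This contradicts the maximum principle, because $\|\RE w\|^2$ is strictly plurisubharmonic on $\cH$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
Apply Theorem~\ref{thm:limit} to the sequence $w_n=\RE(t_n\alpha)+i\eta_n$ of Lemma~\ref{lem:infinity}, and put
$$Z=\big\{h\in\cH:\big((\xi'+w_*+h)^{1,0},(\xi+w_*+h)^{0,1}\big)\in Z_\varepsilon\big\}.$$
This set is the preimage of $Z_\varepsilon$ under a complex affine isomorphism. By Theorem~\ref{thm:glue} it is analytic of dimension at most $2g-2$. By (A2) there are a complex linear plane $L\subset\cH$ and $\delta>0$ such that $Z$ does not meet the sphere $\Sigma=\{h\in L:\|h\|=\delta\}$.

For each $n$, the analytic set $\{h\in L:w_*+w_n+h\in\cW\}$ has positive dimension at $0$ by \eqref{eq:slice}. It must meet $\Sigma$, for otherwise its part inside $\Sigma$ would be compact, and hence finite by (A3). Choose $h_n\in\Sigma$ in this set. Along a subsequence $h_n\to h\in\Sigma$. Theorem~\ref{thm:limit}, applied to $w_*+h_n\to w_*+h$, gives $h\in Z$. This is a contradiction.
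\end{proof}

\subsection{The Phillips--Sarnak conjecture}\label{subsec:PS}

With or without cusps, let $\T(T)$ be the set of $\chi_w\in\T$ such that $\cS(w,\lambda)\neq0$ for some $\lambda\in[0,T]$. For a unitary character all eigenvalues are real and non-negative.

\begin{thm}\label{thm:real}
The set $\T(T)$ is compact and subanalytic, of dimension at most $2g-1$. The union $\bigcup_{T>0}\T(T)$ is meagre and has Haar measure zero.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:analytic}, Theorem~\ref{thm:codim} and (A4), the analytic set $\cV$ has complex dimension at most $2g-1$. Let $\cV_\R$ be its intersection with $\{\RE w=0\}\times\R$, which is a real form of $\cH\times\C$. If $\cV_\R$ contained a real analytic submanifold of dimension $2g$, then $\cV$ would contain its local complexification, of complex dimension $2g$. So the real analytic set $\cV_\R$ has dimension at most $2g-1$.

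The set $\T(T)$ is the projection to $\T$ of the compact semianalytic set $(\cV_\R\cap\{0\leq\lambda\leq T\})/\Lambda$. It is therefore compact and subanalytic, of dimension at most $2g-1$. In particular it is nowhere dense and null. Taking the union over integers $T$ gives the last assertion.
\end{proof}

\begin{rmrk}\label{rmk:sharp}
Suppose that $Y$ has a single cusp and an orientation-reversing isometric involution $\iota$. The imaginary forms with $\iota^*w=w$ define a subtorus of $\T$ of dimension $g$. For these we can choose $w_c$ to be $\iota$-invariant, and then $\Delta_w$ preserves the space of $\iota$-odd functions. Odd functions have zero constant term, so by \eqref{eq:wirt} the spectrum on this space is discrete and consists of cusp forms. Its lowest eigenvalue is bounded on the subtorus, which therefore lies in $\T(T)$ for large $T$. The commutator subgroup of $\PSL(2,\Z)$, with $\iota(z)=-\bar z$, is an example with $g=1$. For this group the dimension bound in Theorem~\ref{thm:real} is attained.
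\end{rmrk}

\begin{proof}[Proof of Corollary~\ref{cor:covers}]
The group $\Gamma_N$ contains all parabolic elements of $\Gamma$. Its space of cusp forms is therefore the direct sum of the spaces of cusp forms for $(\Gamma,\chi)$, over the $\chi\in\T$ with $\chi^N=1$. By Theorem~\ref{thm:real} and (A5), the set $\T(T)$ is covered by $O(N^{2g-1})$ balls of radius $1/N$. Each ball contains a bounded number of these characters. By Lemma~\ref{lem:count} each character contributes a bounded number of cusp forms of eigenvalue at most $T$. This proves the first assertion.

For the second, let $\Gamma^{(0)}$ be the commutator subgroup of $\PSL(2,\Z)$, which has index six and genus one. Given $\Gamma^{(k-1)}$, let $\Gamma'$ be its intersection with the principal congruence subgroup of level $k$. The group $\Gamma'$ has positive genus, since it has finite index in $\Gamma^{(0)}$. Put $\Gamma^{(k)}=\Gamma'_N$, with $N$ so large that
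$$M(\Gamma^{(k)},k)\leq\tfrac1k\,[\PSL(2,\Z):\Gamma^{(k)}].$$
The group $\Gamma^{(k)}$ is generated by the commutators, the $N$-th powers and the parabolic and elliptic elements of $\Gamma'$. Conjugation by $\PSL(2,\Z)$ preserves this set, so $\Gamma^{(k)}$ is normal. The intersection of the $\Gamma^{(k)}$ is trivial, because that of the principal congruence subgroups is.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
An eigenspace of dimension at least two contains a non-zero function which vanishes at one point above $p$, and hence at all of them. So a unitary character with a multiple eigenvalue belongs to $\bigcup_T\T(T)$, and Theorem~\ref{thm:real} applies.
\end{proof}

Finally, when $\Gamma$ has cusps, the non-zero elements of $\cS(w,\lambda)$ are exactly the Maass cusp forms. Theorems~\ref{thm:codim} and~\ref{thm:real} then give Theorem~\ref{thm:main}.

\end{document}
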